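\documentclass[a4paper]{amsart}
\usepackage{amssymb,hyperref}

\DeclareMathOperator{\Cu}{Cu}
\DeclareMathOperator{\LAff}{LAff}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\QT}{QT}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\her}{her}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\hocolim}{hocolim}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ca}{$C^*$-algebra}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{prp}[lma]{Proposition}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{pgr}[lma]{}
\newtheorem{dfn}[lma]{Definition}
\newtheorem{rmk}[lma]{Remark}
\newtheorem{qst}[lma]{Question}
\numberwithin{equation}{lma}

\title[Ranks of operators and finite real rank]{Ranks of operators in $C^*$-algebras with finite real rank, and a counterexample to the rank problem}
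\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 46L05; Secondary 19K14, 46L35, 46L85, 55R37}

\begin{document}

\begin{abstract}
Let $A$ be a separable, unital \ca{} that has finite real rank and no finite-dimensional representations.
We prove that the ranks of operators in $A\otimes\KK$ include all strictly positive, lower semicontinuous, affine functions on the quasitrace simplex.
In particular, the known result for stable rank one extends to every finite stable rank.

The hypothesis on the real rank cannot be removed:
we construct a unital, simple AH-algebra with infinitely many extreme traces for which every continuous rank function is constant.
This answers a question of N.~Brown in the negative.
\end{abstract}

\maketitle

\section{Introduction}

In a $\mathrm{II}_1$ factor, each number between $0$ and $1$ is the dimension of a projection.
For a unital \ca{} $A$, dimension is a function on the simplex $K=\QT_1(A)$ of normalized $2$-quasitraces.
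A positive operator $a\in A\otimes\KK$ has the \emph{rank}
\[
\rk(a)\colon K\to[0,\infty],\qquad \rk(a)(\tau)=d_\tau(a)=\lim_n\tau(a^{1/n}).
\]
If $a$ is full, then $\rk(a)$ lies in the set $\LAff(K)_{++}$ of strictly positive, lower semicontinuous, affine functions.
One says that \emph{all ranks occur} in $A$ if every member of $\LAff(K)_{++}$ arises in this way.
The following \emph{rank problem} is attributed to N.~Brown;
see \cite[Question~1.1]{Thi20} and \cite[Problem~XXIII]{STW}.

\begin{qst}
\label{qst:range}
Do all ranks occur in every separable, unital, simple, non-elementary, stably finite \ca?
\end{qst}

The work closest to ours is the following.
\begin{enumerate}
\item
The answer is positive for $\mathcal{Z}$-stable algebras, by Brown--Perera--Toms \cite{BPT} and Elliott--Robert--Santiago \cite{ERS}.
Dadarlat--Toms \cite{DT} treated algebras with strict comparison under assumptions on the trace simplex.
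\item
Thiel \cite[Theorem~8.11]{Thi20} proved that the answer is positive for stable rank one.
Antoine--Perera--Robert--Thiel \cite[Theorems~7.13 and~7.14]{APRT} extended this to nonsimple algebras of stable rank one.
\item
Recently, Thiel \cite{Thi26} showed that, for every unital, simple, non-elementary \ca{}, strictly positive, continuous, affine functions on the tracial states can be uniformly \emph{approximated} by ranks.
Under strict comparison by traces this gives exact realization, and it is one ingredient in the proof of the Toms--Winter conjecture in \cite{EHS}.
Question~\ref{qst:range} itself is recorded as open in the introduction of \cite{EHS}.
\end{enumerate}

Our first result replaces stable rank one by finiteness of the real rank.

\begin{thm*}[\ref{prp:realize}]
Let $A$ be a separable, unital \ca{} with finite real rank and with no nonzero finite-dimensional representations.
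Then for every $f\in\LAff(\QT_1(A))_{++}$ there is $a\in(A\otimes\KK)_+$ such that $\rk(a)=f$.
\end{thm*}

Finite stable rank implies finite real rank.
The theorem therefore contains the main theorem of \cite{Thi20}, and extends it to every finite value of the stable rank.
Each of these values is attained by a unital, simple AH-algebra \cite{Vil99}.
We do not assume simplicity, exactness or any form of comparison, and quasitraces need not be traces.

Our second result shows that the answer to Question~\ref{qst:range} is negative, even for nuclear algebras.

\begin{thm*}[\ref{prp:example}]
There is a separable, unital, simple, non-elementary AH-algebra $A$ such that $\QT_1(A)=T_1(A)$ is an infinite-dimensional Bauer simplex, and such that no nonconstant, continuous, affine function on $T_1(A)$ is the rank of an element of $(A\otimes\KK)_+$.
\end{thm*}

Thus the hypothesis on the real rank in the first theorem cannot be dropped, and the approximation in \cite{Thi26} cannot be improved to an equality.

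\subsection*{Methods}
The first theorem rests on a general position result, Theorem~\ref{prp:generic}:
if the real rank is finite, then a generic operator in $\overline{aM_n(A)b}$ has the largest possible rank at all extreme quasitraces simultaneously.
The reason is a count of parameters.
Near an extreme quasitrace, $A$ resembles an algebra of $N\times N$ matrices, for any $N$ we like.
A rank defect of size $1/l$ leaves a block with $(N/l)^2$ entries that can be perturbed freely.
If the real rank is less than $k$, then $kN$ entries suffice to move this block away from zero.

The same quadratic count, in the form of a codimension, underlies the work of Toms \cite{Tom26} and Kessinger--Toms \cite{KT} on dimension growth and uniform property~$\Gamma$.
For stable rank one, a related tracial regularity property was proved by Fu \cite{Fu}.

Given general position, we approximate ranks by Thiel's method of taking infima of `chisels' \cite{Thi20}.
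The passage to exact realization in \cite{Thi20} uses weak cancellation.
We use instead a comparison result with an error of small rank, which also follows from general position.

The counterexample is an inductive limit in the tradition of Villadsen \cite{Vil98,Vil99};
compare also the tensor products of homogeneous algebras in \cite{HRW}.
Each connecting map tensors with a vector bundle and adds a point evaluation.
Our bundles come from irreducible representations of finite $2$-groups.
In place of characteristic classes, we use theorems of Dwyer--Zabrodsky \cite{DZ} and Broto--Levi--Oliver \cite{BLO}, which grew out of the work of Miller and Lannes on the Sullivan conjecture.
They imply that a copy of such a bundle cannot be made to disappear a few dimensions at a time.
A nonconstant, continuous rank function would make it do so.

Sections~\ref{sec:Edwards}--\ref{sec:realize} prove the first theorem.
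Sections~\ref{sec:rigid} and~\ref{sec:example} prove the second, and can be read directly after Section~\ref{sec:prelim}.

\section{Preliminaries}
\label{sec:prelim}

Let $A$ be a unital \ca.
The facts below are standard;
see \cite[Sections~2 and~3]{Thi20} and \cite{ERS}.
We regard $A\subseteq M_n(A)\subseteq A\otimes\KK$ as upper left corners, and set $M_\infty(A):=\bigcup_nM_n(A)$.
For functions, $f<g$ means strict inequality at every point.

\begin{pgr}
\label{pgr:Cu}
We write $\precsim$ for Cuntz subequivalence, $\Cu(A)$ for the Cuntz semigroup, $\ll$ for its way-below relation, and $\her(b)$ for the hereditary subalgebra generated by $b$.
If $a,b$ are positive and $\|a-b\|<\varepsilon$, then $(a-\varepsilon)_+\precsim b$.
If $a\precsim b$ and $\varepsilon>0$, then R{\o}rdam's lemma provides $\delta>0$ and $z$ with $z^*z=(a-\varepsilon)_+$ and $zz^*\in\her((b-\delta)_+)$.
For $a\in(A\otimes\KK)_+$, every $(a-\varepsilon)_+$ is Cuntz equivalent to an element of $M_\infty(A)_+$.
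We use axiom (O5) in the following form:
given $c'\ll c\leq x$ in $\Cu(A)$, there is $z$ with $c'+z\leq x\leq c+z$.

For $\delta>0$ and $t\geq0$, set
\[
\chi_\delta(t):=\min\{1,(t/\delta-1)_+\},\qquad \psi_\delta(t):=(1-t/\delta)_+.
\]
Then $\chi_\delta\psi_\delta=0$, and $\chi_\delta(a)$ acts as a unit on $(a-2\delta)_+$.
If $N[a]\leq[b]$, then there are $s_1,\ldots,s_N\in A\otimes\KK$ with
\begin{equation}
\label{eq:rows}
s_i^*s_i=\chi_\delta(a),\qquad s_i^*s_{i'}=0\ \text{ for } i\neq i',\qquad s_is_i^*\in\her(b).
\end{equation}
Indeed, R{\o}rdam's lemma for $a\otimes1_N\precsim b\oplus0$ gives such elements with $(a-\delta/2)_+$ in place of $\chi_\delta(a)$, and one multiplies them on the right by a suitable function of $a$.
\end{pgr}

\begin{pgr}
\label{pgr:rank}
The set $K:=\QT_1(A)$ is compact and convex, and it is metrizable if $A$ is separable.
For $\tau\in K$, the map $d_\tau\colon\Cu(A)\to[0,\infty]$ preserves addition, order and suprema of increasing sequences.
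For arbitrary $x\in A\otimes\KK$, set $d_\tau(x):=d_\tau(x^*x)$.
Then
\[
d_\tau(x^*)=d_\tau(x),\qquad d_\tau(x+y)\leq d_\tau(x)+d_\tau(y),\qquad d_\tau(xy)\leq\min\{d_\tau(x),d_\tau(y)\}.
\]
If $a,b\in\her(c)_+$ are orthogonal, then $d_\tau(a)+d_\tau(b)\leq d_\tau(c)$.

The function $(x,\tau)\mapsto d_\tau(x)$ is jointly lower semicontinuous, since ranks are lower semicontinuous and $\|x^*x-y^*y\|<\delta$ implies $\rk((x^*x-\delta)_+)\leq\rk(y^*y)$.
If $g$ is continuous on $K$, then compactness gives
\begin{equation}
\label{eq:Dini}
g<\rk(a)\quad\Longrightarrow\quad g<\rk((a-\delta)_+)\ \text{ for all sufficiently small }\delta>0.
\end{equation}
The function $\tau\mapsto\tau(\chi_\delta(a))$ belongs to the space $\Aff(K)$ of continuous, real-valued, affine functions, and it lies between $\rk((a-2\delta)_+)$ and $\rk(a)$.
\end{pgr}

\begin{pgr}
\label{pgr:Bauer}
By Bauer's principle, a lower semicontinuous, affine function $K\to(-\infty,\infty]$ attains its minimum on the extreme boundary $\partial_eK$, and two such functions that agree on $\partial_eK$ are equal \cite[Propositions~3.3 and~3.4]{Thi20}.
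If $K$ is metrizable, then each $f\in\LAff(K)_{++}$ is the supremum of a sequence $0<g_0<g_1<\cdots$ in $\Aff(K)$;
this follows from \cite[Lemma~3.6]{Thi20}.
\end{pgr}

\begin{pgr}
The \emph{real rank} $\mathrm{rr}(A)$ is less than $k$ if the self-adjoint tuples $(h_1,\ldots,h_k)$ for which $\sum_mh_m^2$ is invertible are dense in $(A_{\mathrm{sa}})^k$.
It is bounded in terms of the stable rank by $\mathrm{rr}(A)\leq2\,\mathrm{sr}(A)-1$;
see \cite[Proposition~1.2]{BP}.
\end{pgr}

\section{Consequences of Edwards' condition}
\label{sec:Edwards}

In this section, $A$ is a unital \ca{} with no nonzero finite-dimensional representations, $K:=\QT_1(A)$, and $\tau\in\partial_eK$.
By \cite[Theorem~4.7]{Thi20}, which holds for all unital \ca{s}, $\tau$ satisfies \emph{Edwards' condition}:
\[
\min\{d_\tau(x),d_\tau(y)\}=\sup\{d_\tau(c):c\leq x,y\}\qquad\text{for all }x,y\in\Cu(A).
\]
We adapt arguments from \cite[Sections~4 and~5]{Thi20} so that they do not use simplicity.

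\begin{lma}
\label{prp:local}
The following statements hold.
\begin{enumerate}
\item
The set $d_\tau(\Cu(A))$ is dense in $[0,\infty]$.
\item
Let $x,y\in\Cu(A)$ satisfy $d_\tau(x)\leq d_\tau(y)<\infty$, and let $\varepsilon>0$.
Then $x\leq y+z$ for some $z$ with $d_\tau(z)<\varepsilon$.
\item
Let $x_1,\ldots,x_p\in\Cu(A)$, let $n_1,\ldots,n_p\geq1$, and let $t>0$ satisfy $n_it<d_\tau(x_i)$ for all $i$.
Then there is $c\in\Cu(A)$ with $d_\tau(c)>t$ and $n_ic\leq x_i$ for all $i$.
\end{enumerate}
\end{lma}
\begin{proof}
(1)
The set $J:=\{x\in A:d_\tau(x)=0\}$ is a proper, closed ideal.
The quotient $A/J$ is infinite-dimensional, so some self-adjoint $h\in A$ has an image in $A/J$ with infinite spectrum.
For each $N$, functional calculus of $h$ produces $N$ pairwise orthogonal, positive elements outside $J$.
On one of them, $d_\tau$ takes a value in $(0,1/N]$.
Now take multiples.

(2)
Edwards' condition gives $c'\ll c\leq x,y$ with $d_\tau(c')>d_\tau(x)-\varepsilon$.
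Any $z$ with $c'+z\leq x\leq c+z$ is as required.

(3)
By Edwards' condition, finitely many elements on which $d_\tau$ exceeds $t$ have a common lower bound on which $d_\tau$ exceeds $t$.
It therefore suffices to prove:
if $nt<d_\tau(x)$, then there are $c_1,\ldots,c_n$ with $\sum_ic_i\leq x$ and $d_\tau(c_i)>t$.
This is trivial for $n=1$.
For $n>1$, use (1) to find $y$ with $t<d_\tau(y)<d_\tau(x)-(n-1)t$.
Choose $c_n\ll c\leq x,y$ with $d_\tau(c_n)>t$, and $z$ with $c_n+z\leq x\leq c+z$.
Then $d_\tau(z)>(n-1)t$, and induction applies to $z$.
\end{proof}

\begin{lma}
\label{prp:chisel}
Let $g\in\Aff(K)$ be strictly positive, and let $t>g(\tau)$.
Then there is $a\in(A\otimes\KK)_+$ with $g<\rk(a)$ and $d_\tau(a)<t$.
\end{lma}
\begin{proof}
By Lemma~\ref{prp:local}(2), the set $L:=\{x\in\Cu(A):d_\tau(x)<t\}$ is upward directed.
Since $K$ is compact and ranks are lower semicontinuous, it is enough to find, for each $\sigma\in K$, some $z\in L$ with $d_\sigma(z)>g(\sigma)$.
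For $\sigma=\tau$, use Lemma~\ref{prp:local}(1).

Let $\sigma\neq\tau$.
There is a positive contraction $h\in A$ with $\sigma(h)\neq\tau(h)$.
Replacing $h$ by $1-h$ if necessary, we have $\sigma(h)>\tau(h)$.
Since $\sigma(h)=\int_0^1d_\sigma((h-s)_+)\,ds$, and likewise for $\tau$, some $x=[(h-s)_+]$ satisfies $d_\sigma(x)>d_\tau(x)$.
Choose positive integers $m,n$ with $m\,d_\tau(x)\leq n<m\,d_\sigma(x)-g(\sigma)$.
By Lemma~\ref{prp:local}(2), there is $z\in L$ with $mx\leq n[1]+z$.
Then $d_\sigma(z)>g(\sigma)$.
\end{proof}

\section{Operators of maximal rank}
\label{sec:generic}

In this section and the next, $A$ is a separable, unital \ca{} with no nonzero finite-dimensional representations, $k$ is an integer with $\mathrm{rr}(A)<k$, and $K:=\QT_1(A)$.
For integers $l\geq1$, set
\[
\gamma_l:=\frac{1}{8k^3l^4}.
\]
The important feature of the first lemma is that the neighborhood $U$ depends neither on $z$ nor on $\varepsilon$.

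\begin{lma}
\label{prp:block}
Let $\tau\in\partial_eK$, and let $a,b\in M_n(A)_+$ satisfy $d_\tau(a),d_\tau(b)>1/l$.
Then $\tau$ has a neighborhood $U$ in $K$ with the following property:
for all $z\in M_n(A)$ and $\varepsilon>0$ there is $w\in\overline{aM_n(A)b}$ such that $\|w\|<\varepsilon$ and
\[
d_\sigma(z+w)>2\gamma_l\qquad\text{for all }\sigma\in U.
\]
\end{lma}
\begin{proof}
Set $j:=kl$, $N:=kl^2$ and $\eta:=1/(2N(kN+1))$.
Then $j/N=1/l$ and $j^2=kN$.
By Lemma~\ref{prp:local}(3), there is $e_0\in(A\otimes\KK)_+$ with
\[
N[e_0]\leq[1],\qquad j[e_0]\leq[a],[b],\qquad d_\tau(e_0)>1/N-\eta.
\]
Choose $\delta>0$ such that $e':=(e_0-2\delta)_+$ satisfies $d_\tau(e')>1/N-\eta$, and consider the open set
\[
U:=\{\sigma\in K:d_\sigma(e')>1/N-\eta\}.
\]

Set $e:=\chi_\delta(e_0)$.
Apply \eqref{eq:rows} three times to obtain families $s_1,\ldots,s_N$ for $N[e_0]\leq[1]$, $u_1,\ldots,u_j$ for $j[e_0]\leq[a]$, and $v_1,\ldots,v_j$ for $j[e_0]\leq[b]$.
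Define positive elements of $A$ by
\[
P:=\sum_{i=1}^Ns_ies_i^*,\qquad f:=s_1es_1^*,\qquad f':=s_1e's_1^*.
\]
The elements $s_ie's_i^*$ are pairwise orthogonal and Cuntz equivalent to $e'$, and $P$ acts as a unit on them.
Hence $Pf'=ff'=f'$, and
\begin{equation}
\label{eq:errors}
d_\sigma(f')>1/N-\eta,\qquad d_\sigma(1-P)<N\eta\qquad\text{for }\sigma\in U.
\end{equation}

Fix a bijection $(\alpha,\beta)\colon\{1,\ldots,k\}\times\{1,\ldots,N\}\to\{1,\ldots,j\}^2$.
For $m=1,\ldots,k$, define a linear map $\xi_m\colon M_n(A)\to A$ by
\[
\xi_m(x):=\sum_{i=1}^Ns_i\,u_{\alpha(m,i)}^*\,x\,v_{\beta(m,i)}\,s_1^*.
\]
These maps rearrange a $j\times j$ block of $x$ into $k$ columns of length $N$.
Note that $d_\sigma(\xi_m(x))\leq Nd_\sigma(x)$.

Let $z$ and $\varepsilon$ be given, and set $h_m:=\xi_m(z)+\xi_m(z)^*$.
Since $\mathrm{rr}(A)<k$, there are self-adjoint $\zeta_1,\ldots,\zeta_k\in A$ of arbitrarily small norm such that $\sum_m(h_m+\zeta_m)^2$ is invertible.
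Set
\[
y_m:=(1-\tfrac12f)\zeta_m,\qquad
w:=\sum_{m,i}u_{\alpha(m,i)}\,s_i^*\,y_m\,s_1\,v_{\beta(m,i)}^*.
\]
Then $w\in\overline{aM_n(A)b}$, and $\|w\|<\varepsilon$ if the $\zeta_m$ are small enough.

We have $u_{\alpha(m,i)}^*wv_{\beta(m,i)}=es_i^*y_ms_1e$, and so $\xi_m(w)=Py_mf$.
It follows that
\[
\xi_m(w)f'=\zeta_mf'-\tfrac12f\zeta_mf'-(1-P)y_mf',\qquad
\xi_m(w)^*f'=\tfrac12f\zeta_mf'.
\]
Adding $h_mf'$ to the sum of these identities gives
\[
(h_m+\zeta_m)f'=\big(\xi_m(z+w)+\xi_m(z+w)^*\big)f'+(1-P)y_mf'.
\]
Let $\sigma\in U$.
Since $\sum_m(h_m+\zeta_m)^2$ is invertible, \eqref{eq:errors} yields
\[
\frac1N-\eta<d_\sigma(f')\leq\sum_{m=1}^kd_\sigma\big((h_m+\zeta_m)f'\big)\leq2kN\,d_\sigma(z+w)+kN\eta.
\]
By the choice of $\eta$, we obtain $d_\sigma(z+w)>1/(4kN^2)=2\gamma_l$.
\end{proof}

A Schur complement turns this lower bound into an increase of rank.

\begin{lma}
\label{prp:increase}
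Let $a,b\in M_n(A)_+$, and set $E:=\overline{aM_n(A)b}$.
Let $x_0\in E$ and $\tau\in\partial_eK$ satisfy $d_\tau(x_0)+1/l<\min\{d_\tau(a),d_\tau(b)\}$.
Then there are an open neighborhood $O\subseteq E$ of $x_0$ and a compact neighborhood $U\subseteq K$ of $\tau$ such that
\[
O':=\{x\in O:d_\sigma(x)>d_\tau(x_0)+\gamma_l\text{ for all }\sigma\in U\}
\]
is open and dense in $O$.
\end{lma}
\begin{proof}
Choose $\delta>0$ such that $c:=(x_0^*x_0-2\delta)_+$ satisfies $d_\tau(c)>d_\tau(x_0)-\gamma_l$.
Let $g(t):=\chi_\delta(t)/t$, with $g(0):=0$, and set
\begin{align*}
p&:=\chi_\delta(x_0^*x_0), & a_1&:=\psi_\delta(x_0x_0^*)\,a\,\psi_\delta(x_0x_0^*),\\
y&:=x_0^*\,g(x_0x_0^*), & b_1&:=\psi_\delta(x_0^*x_0)\,b\,\psi_\delta(x_0^*x_0).
\end{align*}
Then $yx_0=p$ and $ya_1=0=b_1p$.
The element $1-\psi_\delta(x_0x_0^*)$ belongs to $\her(x_0x_0^*)\subseteq\her(a)$.
Hence $a_1\in\her(a)$, and
\[
d_\tau(a)\leq d_\tau\big(\psi_\delta(x_0x_0^*)a^{1/2}\big)+d_\tau\big(1-\psi_\delta(x_0x_0^*)\big)\leq d_\tau(a_1)+d_\tau(x_0).
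\]
Thus $d_\tau(a_1)>1/l$.
In the same way, $b_1\in\her(b)$ and $d_\tau(b_1)>1/l$.
In particular, $E_1:=\overline{a_1M_n(A)b_1}$ is contained in $E$.
Apply Lemma~\ref{prp:block} to $a_1$ and $b_1$, and shrink the resulting neighborhood to a compact neighborhood $U$ on which $\rk(c)>d_\tau(x_0)-\gamma_l$.

For $x\in E$, set $D(x):=yxp+1-p^2$.
Since $D(x_0)=1$, the set $O$ of those $x\in E$ for which $D(x)$ is invertible in $M_n(A)$ is an open neighborhood of $x_0$.
For $x\in O$, set $S(x):=x-xpD(x)^{-1}yx$.
Elementary row and column operations transform
\[
\begin{pmatrix}D(x)&yx\\xp&x\end{pmatrix}
=\begin{pmatrix}y\\1\end{pmatrix}x\begin{pmatrix}p&1\end{pmatrix}
+\begin{pmatrix}1-p^2&0\\0&0\end{pmatrix}
\]
into $D(x)\oplus S(x)$.
As $1-p^2$ is orthogonal to $c$, we get
\begin{equation}
\label{eq:Schur}
n+d_\sigma(S(x))\leq d_\sigma(x)+d_\sigma(1-p^2)\leq d_\sigma(x)+n-d_\sigma(c)\qquad\text{for }\sigma\in K.
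\end{equation}

Let $x\in O$.
Every $w\in E_1$ satisfies $yw=0=wp$, so that $D(x+w)=D(x)$ and $S(x+w)=S(x)+w$.
Lemma~\ref{prp:block}, used with $z=S(x)$, provides arbitrarily small $w\in E_1$ with $d_\sigma(S(x+w))>2\gamma_l$ for all $\sigma\in U$.
By \eqref{eq:Schur}, we then have $x+w\in O'$.
So $O'$ is dense in $O$.
It is open because $U$ is compact and $(x,\sigma)\mapsto d_\sigma(x)$ is lower semicontinuous.
\end{proof}

\begin{thm}
\label{prp:generic}
Let $a,b\in M_n(A)_+$.
Then all $x$ in a dense $G_\delta$-subset of $\overline{aM_n(A)b}$ satisfy
\[
d_\tau(x)=\min\{d_\tau(a),d_\tau(b)\}\qquad\text{for every }\tau\in\partial_eK.
\]
\end{thm}
\begin{proof}
Set $E:=\overline{aM_n(A)b}$.
For $x\in E$ we have $xx^*\in\her(a)$ and $x^*x\in\her(b)$, which gives the inequality `$\leq$'.
For integers $l\geq1$ and $i\geq0$, let $Z_{l,i}$ be the set of pairs $(x,\tau)\in E\times\partial_eK$ with
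\[
i\gamma_l\leq d_\tau(x)<(i+1)\gamma_l,\qquad d_\tau(x)+1/l<\min\{d_\tau(a),d_\tau(b)\}.
\]
By Baire's theorem, it suffices to show that the projection of each $Z_{l,i}$ to $E$ is meager.

Given $(x_0,\tau)\in Z_{l,i}$, take $O$, $O'$ and $U$ from Lemma~\ref{prp:increase}.
If $(x,\sigma)$ lies in $Z_{l,i}\cap(O\times U)$, then $d_\sigma(x)<d_\tau(x_0)+\gamma_l$, and so $x$ belongs to the nowhere dense set $O\setminus O'$.
Since $Z_{l,i}$ is second countable, it is covered by countably many of the neighborhoods $O\times U$.
\end{proof}

\section{Realizing ranks}
\label{sec:realize}

We keep the assumptions of Section~\ref{sec:generic}.
The proof of the first proposition follows the idea of \cite[Lemma~8.1]{Thi20}, with Theorem~\ref{prp:generic} as the source of infima.

\begin{prp}
\label{prp:approx}
Let $g\in\Aff(K)$ be strictly positive, and let $\varepsilon>0$.
Then there is $a\in M_\infty(A)_+$ with $g<\rk(a)<g+\varepsilon$.
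\end{prp}
\begin{proof}
Let $\mathcal{D}$ be the set of $h\in\Aff(K)$ such that $g<\rk(a)\leq h$ for some $a\in M_\infty(A)_+$.
If $c\in(A\otimes\KK)_+$ satisfies $g<\rk(c)$, then $\mathcal{D}$ contains a function below $\rk(c)$.
Indeed, by \eqref{eq:Dini} we can take $\sigma\mapsto\sigma(\chi_\delta(c))$ for small $\delta$.

We claim that $\mathcal{D}$ is downward directed.
Let $g<\rk(a_i)\leq h_i$, with $a_1,a_2\in M_n(A)_+$.
Theorem~\ref{prp:generic} gives $c\precsim a_1,a_2$ whose rank on $\partial_eK$ is the minimum of $\rk(a_1)$ and $\rk(a_2)$.
Then $\rk(c)-g$ is strictly positive on $\partial_eK$, and hence on $K$ by \ref{pgr:Bauer}.
So there is $h\in\mathcal{D}$ with $h\leq\rk(c)\leq h_1,h_2$.

It follows that the pointwise infimum $h_\infty$ of $\mathcal{D}$ is affine and upper semicontinuous.
By Lemma~\ref{prp:chisel}, it agrees with $g$ on $\partial_eK$.
Applying \ref{pgr:Bauer} to $-h_\infty$ and $-g$, we get $h_\infty=g$.
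By compactness and directedness, some $h\in\mathcal{D}$ satisfies $h<g+\varepsilon$.
\end{proof}

\begin{prp}
\label{prp:compare}
Let $a,b\in M_n(A)_+$ satisfy $\rk(a)\leq\rk(b)$, and let $\delta,\varepsilon>0$.
Then there is $e\in M_n(A)_+$ such that $(a-\delta)_+\precsim b\oplus e$ and $\rk(e)<\varepsilon$.
\end{prp}
\begin{proof}
Take $x$ as in Theorem~\ref{prp:generic}, and set $c:=xx^*$.
Then $c\in\her(a)$ and $c\precsim b$.
Moreover, $\rk(c)=\rk(a)$ on $\partial_eK$, and thus on $K$.
Set $u:=\psi_\delta(a)$.

We claim that $\rk(c+u)=n$.
Fix $\eta\in(0,1)$.
For $0<\theta\leq\delta$, consider the row $z:=(c^{1/2},\psi_\theta(a)^{1/2})$, which satisfies $zz^*\leq c+u$.
Since $c\in\her(a)$, we have $\|c^{1/2}\psi_\theta(a)^{1/2}\|\to0$ as $\theta\to0$.
So for small $\theta$ the matrix $z^*z$ is within $\eta$ of $c\oplus\psi_\theta(a)$, and
\[
(c-\eta)_+\oplus(\psi_\theta(a)-\eta)_+\precsim c+u.
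\]
The element $a+(\psi_\theta(a)-\eta)_+$ is invertible in $M_n(A)$.
Therefore
\[
\rk(c+u)\geq\rk((c-\eta)_+)+n-\rk(a).
\]
Letting $\eta\to0$ proves the claim.

By \eqref{eq:Dini}, there is $t>0$ with $\rk((c+u-t)_+)>n-\varepsilon$.
Then $e:=(t-c-u)_+$ satisfies $\rk(e)<\varepsilon$ and $c+u+e\geq t$.
Since $a':=(a-\delta)_+$ is orthogonal to $u$, we conclude that
\[
t(a')^2\leq a'(c+e)a'\precsim c\oplus e\precsim b\oplus e.\qedhere
\]
\end{proof}

\begin{thm}
\label{prp:realize}
Let $A$ be a separable, unital \ca{} with finite real rank (for example, with finite stable rank) and with no nonzero finite-dimensional representations.
Then for every $f\in\LAff(\QT_1(A))_{++}$ there is $a\in(A\otimes\KK)_+$ such that $\rk(a)=f$.
\end{thm}
\begin{proof}
We may assume that $K=\QT_1(A)$ is nonempty.
Choose $0<g_0<g_1<\cdots$ in $\Aff(K)$ with supremum $f$, and $\varepsilon_i>0$ with $g_i+2\varepsilon_i\leq g_{i+1}$.
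Proposition~\ref{prp:approx} gives $b_i\in M_\infty(A)_+$ with $g_i<\rk(b_i)<g_i+\varepsilon_i$.
We construct $a_i\in M_\infty(A)_+$ and $\delta_i>0$ such that
\[
g_i<\rk((a_i-\delta_i)_+),\qquad \rk(a_i)<g_{i+1},\qquad (a_i-\delta_i)_+\precsim(a_{i+1}-\delta_{i+1})_+.
\]

Set $a_0:=b_0$, and obtain $\delta_0$ from \eqref{eq:Dini}.
Suppose that $a_i$ and $\delta_i$ have been chosen.
Then $\rk(a_i)<\rk(b_{i+1})$.
By Proposition~\ref{prp:compare}, there is $e\in M_\infty(A)_+$ with $\rk(e)<\varepsilon_{i+1}$ and
\[
(a_i-\delta_i/2)_+\precsim b_{i+1}\oplus e=:a_{i+1}.
\]
We have $g_{i+1}<\rk(a_{i+1})<g_{i+2}$.
By \eqref{eq:Dini} and R{\o}rdam's lemma, every sufficiently small $\delta_{i+1}$ completes the step.

Let $a$ represent the supremum of the increasing sequence $([(a_i-\delta_i)_+])_i$ in $\Cu(A)$.
Then $\rk(a)=\sup_ig_i=f$.
\end{proof}

\section{Rigid projections}
\label{sec:rigid}

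This section contains the topology behind the counterexample.
We write $\rank$ for the usual rank of a Hilbert space operator, and $[X,Z]$ for the set of homotopy classes of maps $X\to Z$.

\begin{pgr}
Let $H$ be a separable, infinite-dimensional Hilbert space.
For integers $R,\Delta\geq1$, we equip
\[
\B(R,\Delta):=\{h\in\KK(H):0\leq h\leq1,\ \rank(h)<R,\ \rank(h-h^2)<\Delta\}
\]
with the norm topology.
Operators on other separable Hilbert spaces, such as $H\oplus H$ or $H\otimes H$, are transported to $H$ by an isometry.
Any two isometries into $H$ are joined by a strongly continuous path of isometries, so this choice does not affect homotopy classes of maps into $\B(R,\Delta)$.
\end{pgr}

\begin{dfn}
Let $q\colon X\to\KK(H)$ be a continuous map whose values are projections of rank $r\geq1$.
We call $q$ \emph{$(R,\Delta)$-rigid} if there are no maps
\[
\alpha\colon X\to\B(r,\Delta),\qquad\beta\colon X\to\B(R,\Delta)
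\]
such that $q\oplus\beta$ is homotopic to $\alpha$ in $\B(R+r,\Delta)$.
\end{dfn}

The space $\B(R+r,1)$ consists of projections, on which the rank is locally constant.
Hence every $q$ is $(R,1)$-rigid.
Our aim is to increase $\Delta$ by tensoring $q$ with a suitable bundle;
see Theorem~\ref{prp:rigid}.

\begin{pgr}
\label{pgr:cover}
Let $G$ be a finite group, and let $\pi$ range over its irreducible representations, up to equivalence.
Let $\B_G(R,\Delta)$ be the space of tuples $h=(h_\pi)_\pi$ of positive contractions in $\KK(H)$ with
\begin{equation}
\label{eq:BG}
\sum_\pi\dim(\pi)\rank(h_\pi)<R,\qquad\sum_\pi\dim(\pi)\rank(h_\pi-h_\pi^2)<\Delta.
\end{equation}
For the trivial group this is $\B(R,\Delta)$.

We describe an open cover of this space.
Let $\lambda_1\geq\lambda_2\geq\cdots$ be the eigenvalues of $\bigoplus_\pi h_\pi\otimes1_{\dim\pi}$, and set $\lambda_0:=1$.
The functions $t_j:=\lambda_j-\lambda_{j+1}$, for $0\leq j<R$, are continuous and have sum $1$.
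On the open set $U_j^G:=\{t_j>0\}$, the tuple $P_j(h)$ of spectral projections of the $h_\pi$ for $(\lambda_{j+1},1]$ depends continuously on $h$.
With $J:=\{j:t_j(h)>0\}$, we have
\[
h=\sum_{j\in J}t_j(h)P_j(h),
\]
and the two sums in \eqref{eq:BG} equal $\max J$ and $\max J-\min J$.
Therefore, for a nonempty set $S$ of indices, the straight-line homotopy from $h$ to the average of the $P_j(h)$, $j\in S$, stays in $U_S^G:=\bigcap_{j\in S}U_j^G$.
It retracts $U_S^G$ onto a space of flags.

For a tuple $m=(m_\pi)_\pi$ of nonnegative integers, set $|m|:=\sum_\pi m_\pi\dim\pi$.
The set $U_j^G$ is the disjoint union of the open sets $U(m)$, for $|m|=j$, on which the entries of $P_j(h)$ have ranks $m_\pi$.
Distinct sets $U(m^0),\ldots,U(m^l)$ have a common point exactly when, after reordering,
\begin{equation}
\label{eq:chain}
m^0\leq\cdots\leq m^l\quad\text{and}\quad|m^l|-|m^0|<\Delta.
\end{equation}
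In this case, the retraction shows that their intersection is homotopy equivalent to $\prod_{i,\pi}B\mathrm{U}(m_\pi^i-m_\pi^{i-1})$, where $m^{-1}:=0$.
\end{pgr}

\begin{lma}
\label{prp:simplyConn}
Assume that $\dim\pi+\dim\pi'<\Delta$ whenever $\pi$ and $\pi'$ are distinct irreducible representations of $G$, both of dimension less than $\Delta$.
Then $\B_G(R,\Delta)$ has finitely many path components, and each of them is simply connected with finitely generated homotopy groups.
In particular, this holds for $\B(R,\Delta)$.
\end{lma}
\begin{proof}
The sets $U(m)$ form a finite open cover whose nonempty intersections are simply connected and have finitely generated homology groups.
By Mayer--Vietoris, the homology groups of $\B_G(R,\Delta)$ are finitely generated.
By van Kampen's theorem, its fundamental groupoid is equivalent to that of the nerve of the cover.
In view of Serre's finiteness theorem, it remains to show that every closed edge path in the nerve is null-homotopic.

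The vertices of the nerve are the tuples $m$ with $|m|<R$, and its simplices are the chains \eqref{eq:chain}.
Every edge lies in a simplex whose consecutive vertices differ by a standard basis vector $e_\pi$.
We may thus assume that all steps of the path have the form $\pm e_\pi$.
If the path is not constant, choose a vertex $m$ on it with $|m|$ maximal.
Its neighbors on the path are $m-e_\pi$ and $m-e_{\pi'}$, for some $\pi,\pi'$ of dimension less than $\Delta$.
If $\pi=\pi'$, cancel the two steps.
Otherwise, by assumption, each neighbor spans a simplex together with $m$ and $m-e_\pi-e_{\pi'}$, so we can replace $m$ by $m-e_\pi-e_{\pi'}$.
Both moves decrease the sum of $|m|$ over the vertices of the path.
After finitely many moves the path is constant.
\end{proof}

\begin{pgr}
\label{pgr:tools}
Let $Z^\wedge$ denote the Bousfield--Kan $2$-completion of (the singular complex of) a space $Z$.
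One calls $Z$ \emph{$2$-complete} if $Z\to Z^\wedge$ is a weak equivalence.
We use the following published results.

(H1) \cite[Chapters~I and~VI]{BK}.
Completion preserves disjoint unions and turns mod~$2$ homology equivalences into weak equivalences.
If $Z$ is simply connected with finitely generated homotopy groups, then $Z^\wedge$ is $2$-complete, and $Z\to Z^\wedge$ is a mod~$2$ homology equivalence that induces $\pi_n(Z)\to\pi_n(Z)\otimes\widehat{\ZZ}_2$ on homotopy groups.
Here $\widehat{\ZZ}_2$ denotes the $2$-adic integers.

(H2) Dwyer--Zabrodsky \cite{DZ}; see also \cite[Theorem~3.2]{JMO}.
Let $Q$ be a finite $2$-group and $L$ a compact, connected Lie group.
For a homomorphism $\rho\colon Q\to L$, let $C(\rho)$ be the centralizer of its image.
The homomorphisms $C(\rho)\times Q\to L$, $(c,g)\mapsto c\rho(g)$, induce a weak equivalence
\[
\coprod_\rho BC(\rho)^\wedge\to\Map(BQ,BL^\wedge),
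\]
where $\rho$ runs through representatives of the conjugacy classes of homomorphisms.

(H3) Broto--Levi--Oliver \cite[Proposition~4.2]{BLO}.
Let $Q$ be a finite $2$-group, and let $F$ be a diagram of spaces indexed by a finite poset.
Assume that for every index $c$ and every subgroup $Q_0\leq Q$, the spaces $F(c)$ and $\Map(BQ_0,F(c))$ are $2$-complete and have finite mod~$2$ cohomology in each degree.
Then the natural map
\[
\big(\hocolim\Map(BQ,F)\big)^\wedge\to\Map\big(BQ,(\hocolim F)^\wedge\big)
\]
is a weak equivalence.
(The result is stated there for finite categories whose higher limits vanish above a fixed degree.
Finite posets have this property.)

(H4) \cite[Section~4]{Seg}.
For a finite open cover of a metrizable space $Z$, the natural map from the homotopy colimit of the nonempty intersections to $Z$ is a weak equivalence.
\end{pgr}

By a \emph{$2$-torsion complex} we mean a finite, connected CW-complex whose reduced integral homology groups are finite $2$-groups.
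By the K\"unneth theorem, this class is closed under finite products.

\begin{lma}
\label{prp:torsion}
Let $G$ be a finite $2$-group, let $X$ be a $2$-torsion complex, and let $Z$ be a space satisfying the conclusion of Lemma~\ref{prp:simplyConn}.
\begin{enumerate}
\item
There is a CW-model of $BG$ that is the union of an increasing sequence of $2$-torsion subcomplexes $T_j$, each with more than one point.
\item
The sets $[X\times T_j,Z]$ are finite, and $[X\times BG,Z]=\varprojlim_j[X\times T_j,Z]$.
\item
The map $[X',Z]\to[X',Z^\wedge]$ is bijective for $X'=X$ and for $X'=X\times BG$.
\end{enumerate}
\end{lma}
\begin{proof}
(1)
Let $W$ be a $K(G,1)$ with finite skeleta $W^j$.
Its reduced homology groups are finite $2$-groups.
For $j\geq2$, the kernel of the surjection $H_j(W^j)\to H_j(W)$ is free abelian and consists of spherical classes.
Attach $(j+1)$-cells to $W^j$ along a basis of this kernel.
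The resulting complex $W_j$ has the homology of $W$ in degrees at most $j$, and no homology in higher degrees.
So it is a $2$-torsion complex.
Since $\pi_j(W^{j+1})=0$, the inclusion of $W^j$ extends to a cellular map $W_j\to W^{j+1}\subseteq W_{j+1}$.
The mapping telescope of these maps is a $K(G,1)$, and we let the $T_j$ be its finite initial segments.

(2)
For any base point of $Z$ and $n\geq2$, the groups $H^n(X\times T_j;\pi_nZ)$ and $H^{n-1}(X\times T_j;\pi_nZ)$ are finite, and they vanish for large $n$.
By obstruction theory, $\Map(X\times T_j,Z)$ has finitely many components, each with finite fundamental group.
Hence the $\varprojlim^1$-terms in the Milnor sequence \cite[IX.3.1]{BK} vanish.

(3)
We may assume that $Z$ is path connected.
The map $\pi_n(Z)\to\pi_n(Z)\otimes\widehat{\ZZ}_2$ has a finite kernel of odd order, and its cokernel is a finite power of $\widehat{\ZZ}_2/\ZZ$.
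So the homotopy fiber of $Z\to Z^\wedge$ is connected, and its homotopy groups are $\ZZ[\frac12]$-modules.
The reduced cohomology of $X'$ with coefficients in any such module vanishes.
Since $Z$ and $Z^\wedge$ are simply connected, obstruction theory lifts both maps and homotopies.
\end{proof}

\begin{pgr}
\label{pgr:extraspecial}
For the rest of the section, let $d\geq4$ be a power of $2$, and let $G$ be an extraspecial group of order $2d^2$.
Then $G$ has one irreducible representation $V$ of dimension $d$, and all of its other irreducible representations are one-dimensional.
Thus Lemma~\ref{prp:simplyConn} applies to $G$ whenever $\Delta$ is a multiple of $d$.

We use the model $BG=\bigcup_jT_j$.
Choose pairwise orthogonal, continuous, projection-valued maps $q_\pi\colon BG\to\KK(H)$ whose ranges are isomorphic to the bundles $EG\times_G\pi$.
Define
\[
\Theta\colon\B_G(R,\Delta)\times BG\to\B(R,\Delta),\qquad\Theta(h,y):=\sum_\pi h_\pi\otimes q_\pi(y).
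\]
\end{pgr}

\begin{prp}
\label{prp:Sullivan}
Let $X$ be a $2$-torsion complex, and let $\Delta$ be a multiple of $d$.
Then $\Theta$ induces a bijection
\[
\Theta_*\colon[X,\B_G(R,\Delta)]\to[X\times BG,\B(R,\Delta)].
\]
\end{prp}
\begin{proof}
We omit $R$ and $\Delta$ from the notation.
Let $U_S\subseteq\B$ denote the sets from \ref{pgr:cover} for the trivial group.
The nonzero eigenvalues of $\Theta(h,y)$ are those of $\bigoplus_\pi h_\pi\otimes1_{\dim\pi}$, so $\Theta^{-1}(U_S)=U_S^G\times BG$.
We obtain maps
\[
\theta_S\colon U_S^G\to\Map(BG,U_S^\wedge)
\]
that are natural in $S$.
Here $S$ ranges over the finite poset of nonempty index sets for which $U_S\neq\emptyset$.

Let $S=\{j_0<\cdots<j_l\}$.
Then $U_S\simeq BL$, where $L:=\prod_i\mathrm{U}(j_i-j_{i-1})$ and $j_{-1}:=0$.
The components of $U_S^G$ correspond to the chains \eqref{eq:chain} with $|m^i|=j_i$.
These chains correspond to the conjugacy classes of homomorphisms $\rho\colon G\to L$, where the $i$-th coordinate of $\rho$ has multiplicities $m^i-m^{i-1}$.
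By \ref{pgr:cover} and Schur's lemma, the component belonging to $\rho$ is a model for $BC(\rho)$.

Let $\gamma_{i,\pi}$ be the tautological bundles on this component.
The pullback under $\Theta$ of the $i$-th tautological bundle on $BL$ is the sum of the exterior tensor products $\gamma_{i,\pi}\boxtimes(EG\times_G\pi)$.
Thus, on this component, $\Theta$ is homotopic to the map induced by $C(\rho)\times G\to L$.
By (H1) and (H2), $\theta_S$ is a mod~$2$ homology equivalence.
Applied to the subgroups of $G$, (H1) and (H2) also show that the diagram $S\mapsto U_S^\wedge$ satisfies the assumptions of (H3), since all centralizers involved are products of unitary groups.

Homotopy colimits preserve mod~$2$ homology equivalences.
Using (H1), (H3) and (H4), we obtain weak equivalences
\begin{align*}
\B_G^\wedge\simeq\big(\hocolim U_S^G\big)^\wedge
&\simeq\big(\hocolim\Map(BG,U_S^\wedge)\big)^\wedge\\
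&\simeq\Map\big(BG,(\hocolim U_S^\wedge)^\wedge\big)\simeq\Map(BG,\B^\wedge).
\end{align*}
By naturality, their composite with $\B_G\to\B_G^\wedge$ is adjoint to $\Theta$ followed by $\B\to\B^\wedge$.
By Lemmas~\ref{prp:simplyConn} and~\ref{prp:torsion}(3), $\Theta_*$ is therefore the composite of the bijections
\[
[X,\B_G]\cong[X,\B_G^\wedge]\cong[X\times BG,\B^\wedge]\cong[X\times BG,\B].\qedhere
\]
\end{proof}

\begin{thm}
\label{prp:rigid}
Let $q$ be an $(R,\Delta)$-rigid projection on a $2$-torsion complex $X$.
Then, for all sufficiently large $j$, the projection $(x,y)\mapsto q(x)\otimes q_V(y)$ on $X\times T_j$ is $(dR,d\Delta)$-rigid.
\end{thm}
\begin{proof}
Let $r$ be the rank of $q$.
Let $\mathcal{F}_j$ be the set of pairs
\[
(\alpha,\beta)\in[X\times T_j,\B(dr,d\Delta)]\times[X\times T_j,\B(dR,d\Delta)]
\]
such that $(q\otimes q_V)\oplus\beta\simeq\alpha$ in $\B(d(R+r),d\Delta)$.
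By Lemma~\ref{prp:torsion}(2), these sets form an inverse system of finite sets.
If the statement fails, then they are all nonempty, and so is their inverse limit.
By the same lemma, we then obtain maps $\alpha$ and $\beta$ on $X\times BG$ that satisfy the same relation.

By the surjectivity in Proposition~\ref{prp:Sullivan}, there are maps
\[
\tilde\alpha\colon X\to\B_G(dr,d\Delta),\qquad\tilde\beta\colon X\to\B_G(dR,d\Delta)
\]
with $\Theta_*\tilde\alpha\simeq\alpha$ and $\Theta_*\tilde\beta\simeq\beta$.
Let $\tilde q$ be the tuple with entry $q$ at $V$ and zero elsewhere.
Since $\Theta$ respects direct sums, we have
\[
\Theta_*(\tilde q\oplus\tilde\beta)\simeq(q\otimes q_V)\oplus\beta\simeq\Theta_*\tilde\alpha.
\]
By the injectivity in Proposition~\ref{prp:Sullivan}, $\tilde q\oplus\tilde\beta\simeq\tilde\alpha$ in $\B_G(d(R+r),d\Delta)$.

For every $R'$, the coordinate map $h\mapsto h_V$ sends $\B_G(dR',d\Delta)$ into $\B(R',\Delta)$.
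So $\tilde\alpha_V$ takes values in $\B(r,\Delta)$, $\tilde\beta_V$ takes values in $\B(R,\Delta)$, and $q\oplus\tilde\beta_V\simeq\tilde\alpha_V$ in $\B(R+r,\Delta)$.
This contradicts the rigidity of $q$.
\end{proof}

\section{A simple AH-algebra in which not all ranks occur}
\label{sec:example}

\begin{pgr}
\label{pgr:spaces}
For $n\geq1$, set $d_n:=2^{n+1}$.
For $0\leq n\leq m$, set
\[
r_n:=\prod_{i=1}^n(d_i+1),\qquad D_{n,m}:=\prod_{i=n+1}^md_i,\qquad\kappa_n:=\prod_{i>n}\frac{d_i}{d_i+1}.
\]
Then $\kappa_n>0$, $\kappa_n\to1$, and $r_m/\kappa_m=D_{n,m}r_n/\kappa_n$.

We choose $2$-torsion complexes $Y_1,Y_2,\ldots$, each with more than one point, and projections $v_n\in C(Y_n,\KK(H))$ of rank $d_n$, with the following property:
\begin{enumerate}
\item[($*$)]
For $1\leq n\leq m$ and $1\leq s\leq nr_n$, the projection $1_s\otimes v_{n+1}\otimes\cdots\otimes v_m$ on $Y_{n+1}\times\cdots\times Y_m$ is $(nr_nD_{n,m},D_{n,m})$-rigid.
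\end{enumerate}
For $m=n$ the space is a point and $D_{n,n}=1$, so the condition is automatic.
Suppose that the choices have been made up to $m-1$.
Apply Theorem~\ref{prp:rigid}, with $d=d_m$, to the finitely many projections occurring in ($*$) for $m-1$.
Let $Y_m:=T_j$ for some $j$ that is large enough for all of them, and let $v_m$ be the restriction of $q_V$.
\end{pgr}

\begin{pgr}
Set $X_n:=Y_1\times\cdots\times Y_n$, with $X_0$ a point, and $X_\infty:=\prod_nY_n$.
We write $x|_n$ for the image of $x\in X_\infty$ in $X_n$.
Fix a sequence $(z_n)_{n\geq0}$ in $X_\infty$ all of whose tails are dense.
Let $H_0:=\CC$ and $H_{n+1}:=(H_n\otimes H)\oplus H_n$.
Define injective $^*$-homomorphisms $\varphi_n\colon C(X_n,\KK(H_n))\to C(X_{n+1},\KK(H_{n+1}))$ by
\[
\varphi_n(b)(x,y):=\big(b(x)\otimes v_{n+1}(y)\big)\oplus b(z_n|_n)\qquad(x\in X_n,\ y\in Y_{n+1}).
\]
Set $p_0:=1$ and $p_{n+1}:=\varphi_n(p_n)$, so that $p_n$ has rank $r_n$.
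Let
\[
A_n:=p_nC(X_n,\KK(H_n))p_n,\qquad A:=\varinjlim(A_n,\varphi_n).
\]
We denote the connecting maps $A_n\to A_m$, and their stabilizations, by $\varphi_{n,m}$.
We view elements of $A_n\otimes\KK$ as functions $X_n\to\KK(H_n\otimes H)$.

The algebra $A$ is a separable, unital, infinite-dimensional AH-algebra.
In particular, it is nuclear and stably finite, and $\QT_1(A)=T_1(A)$ by \cite{Haa}.
\end{pgr}

\begin{lma}
\label{prp:traces}
The algebra $A$ is simple.
There is a continuous map $x\mapsto\tau_x$ from $X_\infty$ to $T_1(A)$ such that $\mu\mapsto\int\tau_x\,d\mu(x)$ is an affine homeomorphism from the probability measures on $X_\infty$ onto $T_1(A)$.
For $b\in M_\infty(A_n)_+$ and $x\in X_\infty$, we have
\begin{equation}
\label{eq:fibre}
\frac{\kappa_n}{r_n}\rank b(x|_n)\leq d_{\tau_x}(b)\leq\liminf_m\frac{1}{r_m}\rank\varphi_{n,m}(b)(x|_m).
\end{equation}
\end{lma}
\begin{proof}
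Let $b\in A_n$ be nonzero, and choose $m\geq n$ with $b(z_m|_n)\neq0$.
Then $\varphi_{n,m}(b)$ does not vanish at $z_m|_m$.
Hence $\varphi_{n,m+1}(b)$ vanishes nowhere and is full in $A_{m+1}$.
It follows that $A$ is simple.

Let $\tr$ denote the normalized trace on the fibers.
For $b\in A_n$ and $m\geq n$, set $t_m(x):=\tr\varphi_{n,m}(b)(x|_m)$.
Then
\[
t_{m+1}(x)=\frac{d_{m+1}t_m(x)+t_m(z_m)}{d_{m+1}+1}.
\]
So $t_m$ converges uniformly on $X_\infty$.
The limits define tracial states $\tau_x$ on $A$ that depend continuously on $x$.
The recursion also shows that
\begin{equation}
\label{eq:tau}
\tau_x(b)=\kappa_n\tr b(x|_n)+\omega_n(b)\qquad(b\in A_n),
\end{equation}
where $\omega_n$ is a positive trace on $A_n$ that does not depend on $x$.
This gives the first inequality in \eqref{eq:fibre}.
For the second, we may assume that $\|b\|\leq1$.
Then the right hand side dominates $\tau_x(b^{1/i})$ for every $i$.

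Applying \eqref{eq:tau} to the elements $gp_n$, for $g\in C(X_n)$, we see that $\mu\mapsto\int\tau_x\,d\mu$ is injective.
Let $\tau\in T_1(A)$, and let $b\in A_n$ be self-adjoint.
The restriction of $\tau$ to $A_m$ is an average of fiber traces, so $\tau(b)\leq\max t_m$ for all $m$.
Thus $\tau(b)\leq\max_x\tau_x(b)$.
By the Hahn--Banach theorem, $\tau$ lies in the closed convex hull of the $\tau_x$.
This proves surjectivity.
\end{proof}

\begin{thm}
\label{prp:example}
The algebra $A$ is a separable, unital, simple, non-elementary AH-algebra, and $\QT_1(A)=T_1(A)$ is an infinite-dimensional Bauer simplex.
If $a\in(A\otimes\KK)_+$ and $\rk(a)\in\Aff(T_1(A))$, then $\rk(a)$ is constant.
In particular, Question~\ref{qst:range} has a negative answer.
\end{thm}
\begin{proof}
The first statement follows from Lemma~\ref{prp:traces}.
Suppose that $f:=\rk(a)$ belongs to $\Aff(T_1(A))$ and is not constant.
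By Lemma~\ref{prp:traces}, there are $x,x'\in X_\infty$ and numbers $t,t'$ with
\[
f(\tau_x)<t<t'<f(\tau_{x'}).
\]
We will contradict ($*$).

\emph{Step~1: the choice of $n$ and $s$.}
Choose $\delta>0$ with $d_{\tau_{x'}}((a-3\delta)_+)>t'$.
Choose $n\geq1$ and $b\in M_\infty(A_n)_+$ with $\|a-b\|<\delta$.
Then $(a-3\delta)_+\precsim(b-2\delta)_+$.
We now increase $n$, replacing $b$ by its image.
By the second inequality in \eqref{eq:fibre}, the continuity of $z\mapsto f(\tau_z)$, and $\kappa_n\to1$, we can arrange that:
\begin{enumerate}
\item[(i)]
$\rank(b-2\delta)_+(x'|_n)>t'r_n$;
\item[(ii)]
$f(\tau_z)<t$ for all $z\in X_\infty$ with $z|_n=x|_n$;
\item[(iii)]
$t<\kappa_nt'$ and $\max f<\kappa_nn$.
\end{enumerate}
Set $s:=\lceil t'r_n\rceil$ and $R:=nr_n$.
Then $1\leq s\leq R$.

\emph{Step~2: a map into $\B(RD,D)$.}
Since $f$ is continuous, \eqref{eq:Dini} gives $\eta\in(0,\delta/3)$ with
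\[
f-\kappa_n/r_n<\rk((a-3\eta)_+).
\]
Choose $m>n$ and $c\in M_\infty(A_m)_+$ with $\|a-c\|<\eta$.
Set
\[
h:=\chi_\eta(c),\qquad D:=D_{n,m},\qquad Y:=Y_{n+1}\times\cdots\times Y_m.
\]
We have $h\precsim(c-\eta)_+\precsim a$ and $(a-3\eta)_+\precsim(c-2\eta)_+$.
Moreover, $h-h^2$ and $(c-2\eta)_+$ are orthogonal elements of $\her(h)$.
Therefore
\[
\rk(h)\leq f,\qquad\rk(h-h^2)<\kappa_n/r_n.
\]
We apply the first inequality in \eqref{eq:fibre} at stage $m$, and recall that $r_m/\kappa_m=Dr_n/\kappa_n$.
For every $z\in X_\infty$, this gives
\[
\rank h(z|_m)\leq\frac{Dr_n}{\kappa_n}f(\tau_z),\qquad\rank(h-h^2)(z|_m)<D.
\]
By (ii) and (iii), $h$ maps $X_m=X_n\times Y$ into $\B(RD,D)$, and $\alpha:=h(x|_n,\cdot)$ maps $Y$ into $\B(sD,D)$.
Since $X_n$ is path connected, $h':=h(x'|_n,\cdot)$ is homotopic to $\alpha$ in $\B(RD,D)$.

\emph{Step~3: splitting off a rigid projection.}
By (i), there is a projection $e$ of rank $s$ with $e\,b(x'|_n)\,e\geq2\delta e$.
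As a function on $Y$, the element $\varphi_{n,m}(b)(x'|_n,\cdot)$ has the direct summand $b(x'|_n)\otimes v_{n+1}\otimes\cdots\otimes v_m$.
In this summand, consider the projection
\[
q:=e\otimes v_{n+1}\otimes\cdots\otimes v_m.
\]
It has rank $sD$, and it is $(RD,D)$-rigid by ($*$).

Set $c':=c(x'|_n,\cdot)$.
Since $\|c-\varphi_{n,m}(b)\|<\delta+\eta$, we have
\[
q(c'-2\eta)_+q\geq q(c'-2\eta)q\geq(\delta-3\eta)q.
\]
So $(c'-2\eta)_+q$ is bounded below on the range of $q$.
Its polar part $u$ is therefore continuous on $Y$, and it satisfies $u^*u=q$ and $h'u=u$.
It follows that $\beta:=h'-uu^*$ maps $Y$ into $\B(RD,D)$, and that $\beta u=0$.
For $\theta\in[0,\pi/2]$, let $u_\theta$ be the column with entries $\cos(\theta)q$ and $\sin(\theta)u$.
Then $u_\theta u_\theta^*+(0\oplus\beta)$ is a homotopy from $q\oplus\beta$ to $0\oplus h'$ in $\B(RD+sD,D)$.

Together with Step~2, this shows that $q\oplus\beta$ is homotopic to $\alpha$ in $\B(RD+sD,D)$.
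This contradicts the rigidity of $q$.
\end{proof}

\begin{rmk}
By Theorem~\ref{prp:realize}, the algebra $A$ has infinite real rank and infinite stable rank.
Its stabilization has stable rank two, by \cite[Theorem~6.4]{Rie}, and it has the same Cuntz semigroup as $A$.
Hence the realization results of \cite{APRT} for nonunital algebras of stable rank one do not extend to stable rank two, and the unit in Theorem~\ref{prp:realize} is essential.
\end{rmk}

The functions that Theorem~\ref{prp:example} excludes are nonconstant, so the following case of the rank problem is not decided here.

\begin{qst}
Let $A$ be a separable, unital, simple, non-elementary, stably finite \ca.
Is the constant function $\tfrac12$ the rank of an element of $(A\otimes\KK)_+$?
\end{qst}

\begin{thebibliography}{99}

\bibitem{APRT}
R.~Antoine, F.~Perera, L.~Robert, and H.~Thiel, \emph{$C^*$-algebras of stable rank one and their Cuntz semigroups}, Duke Math. J. \textbf{171} (2022), 33--99.

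\bibitem{BK}
A.~K. Bousfield and D.~M. Kan, \emph{Homotopy limits, completions and localizations}, Lecture Notes in Math. \textbf{304}, Springer, 1972.

\bibitem{BLO}
C.~Broto, R.~Levi, and B.~Oliver, \emph{The homotopy theory of fusion systems}, J. Amer. Math. Soc. \textbf{16} (2003), 779--856.

\bibitem{BP}
L.~G. Brown and G.~K. Pedersen, \emph{$C^*$-algebras of real rank zero}, J. Funct. Anal. \textbf{99} (1991), 131--149.

\bibitem{BPT}
N.~P. Brown, F.~Perera, and A.~S. Toms, \emph{The Cuntz semigroup, the Elliott conjecture, and dimension functions on $C^*$-algebras}, J. Reine Angew. Math. \textbf{621} (2008), 191--211.

\bibitem{DT}
M.~Dadarlat and A.~S. Toms, \emph{Ranks of operators in simple $C^*$-algebras}, J. Funct. Anal. \textbf{259} (2010), 1209--1229.

\bibitem{DZ}
W.~Dwyer and A.~Zabrodsky, \emph{Maps between classifying spaces}, Algebraic topology, Barcelona 1986, Lecture Notes in Math. \textbf{1298}, Springer, 1987, 106--119.

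\bibitem{ERS}
G.~A. Elliott, L.~Robert, and L.~Santiago, \emph{The cone of lower semicontinuous traces on a $C^*$-algebra}, Amer. J. Math. \textbf{133} (2011), 969--1005.

\bibitem{EHS}
S.~Evington, S.~Hua, C.~Schafhauser, A.~Seth, A.~Tikuisis, and S.~White, \emph{Regular simple nuclear $C^*$-algebras}, preprint, arXiv:2610.09390.

\bibitem{Fu}
X.~Fu, \emph{From stable rank one to real rank zero: a note on tracial approximate oscillation zero}, preprint, arXiv:2512.23911.

\bibitem{Haa}
U.~Haagerup, \emph{Quasitraces on exact $C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. \textbf{36} (2014), 67--92.

\bibitem{HRW}
I.~Hirshberg, M.~R{\o}rdam, and W.~Winter, \emph{$C_0(X)$-algebras, stability and strongly self-absorbing $C^*$-algebras}, Math. Ann. \textbf{339} (2007), 695--732.

\bibitem{JMO}
S.~Jackowski, J.~McClure, and B.~Oliver, \emph{Homotopy classification of self-maps of $BG$ via $G$-actions, I and II}, Ann. of Math. (2) \textbf{135} (1992), 183--270.

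\bibitem{KT}
E.~Kessinger and A.~S. Toms, \emph{Subquadratic growth and uniform property $\Gamma$}, preprint, arXiv:2607.23817.

\bibitem{Rie}
M.~A. Rieffel, \emph{Dimension and stable rank in the $K$-theory of $C^*$-algebras}, Proc. London Math. Soc. (3) \textbf{46} (1983), 301--333.

\bibitem{STW}
C.~Schafhauser, A.~Tikuisis, and S.~White, \emph{Nuclear $C^*$-algebras: 99 problems}, M\"unster J. Math., to appear, arXiv:2506.10902.

\bibitem{Seg}
G.~Segal, \emph{Classifying spaces and spectral sequences}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{34} (1968), 105--112.

\bibitem{Thi20}
H.~Thiel, \emph{Ranks of operators in simple $C^*$-algebras with stable rank one}, Comm. Math. Phys. \textbf{377} (2020), 37--76.

\bibitem{Thi26}
H.~Thiel, \emph{Ranks of operators and pureness of $C^*$-algebras}, preprint, arXiv:2610.06761.

\bibitem{Tom26}
A.~S. Toms, \emph{Schubert calculus and uniform property $\Gamma$}, preprint, arXiv:2606.12188.

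\bibitem{Vil98}
J.~Villadsen, \emph{Simple $C^*$-algebras with perforation}, J. Funct. Anal. \textbf{154} (1998), 110--116.

\bibitem{Vil99}
J.~Villadsen, \emph{On the stable rank of simple $C^*$-algebras}, J. Amer. Math. Soc. \textbf{12} (1999), 1091--1102.

\end{thebibliography}

\end{document}
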